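\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thmintro}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\M{\mathcal M}
\def\F{\mathcal F}
\def\E{\mathcal E}
\def\Hc{\mathcal H}
\def\At{\widetilde{\mathcal A}}
\def\sA{\mathsf A}
\def\w{\mathbf w}
\def\pa{\partial}

\begin{document}

\begin{center}
{\huge Tau-functions and monodromy symplectomorphisms\\[4pt]
for arbitrary meromorphic connections}
\end{center}
\begin{center}
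Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Bertola and Korotkin proved the Its--Lisovyy--Prokhorov conjecture for non-resonant Fuchsian systems on the sphere. We prove it for meromorphic connections on compact Riemann surfaces of any genus, with singularities of any formal type, including ramified and resonant ones. The surface, the poles, the irregular types and the monodromy data may all vary. The resulting tau-function generates the monodromy symplectomorphism. It is holomorphic, and its divisor is the non-abelian theta divisor. In genus zero we also construct birational Darboux coordinates in which the extended Jimbo--Miwa--Ueno form is the classical action plus the differential of a rational function, as conjectured by Its and Prokhorov.
\end{abstract}

\tableofcontents

\section{Introduction}

The tau-function of Jimbo, Miwa and Ueno \cite{JMU} is defined by its derivatives in the isomonodromic times, which leave free a factor depending on the monodromy. Building on \cite{Mal,Ber}, Its, Lisovyy and Prokhorov \cite{ILP} extended $d\log\tau$ to a 1-form in both times and monodromy data. They conjectured that its exterior derivative is the symplectic form of the monodromy manifold. Bertola and Korotkin \cite{BK} proved this for Fuchsian systems on the sphere whose residues have simple non-resonant spectrum. They deduced that $\log\tau$ is the generating function of the monodromy map. Our aim is to remove the restrictions on the genus and on the singularities.

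Several other cases have been studied. For irregular poles with distinct leading eigenvalues the monodromy map is symplectic by \cite{Bo1,Bo2,Wo}, and by \cite{Kri} in higher genus. Given \cite{Ber,ILP}, we regard the conjecture for such poles in genus zero as essentially known. Fuchsian systems on a torus are treated in \cite{DDG}. Connections without poles are treated in \cite{BNR} on a fixed curve (see also \cite{BH}), and in \cite{EFW} on a family of curves, in the language of Chern--Simons line bundles. Isomonodromic 2-forms were constructed in \cite{Ya} for unramified poles on the sphere and in \cite{In} for generic ramified poles. Tau-functions of some resonant systems were defined in \cite{BM}. On the monodromy side the symplectic structure is known for all formal types \cite{Bo3,BY}. To our knowledge it has not been related to a tau-function in that generality.

To describe the setting, let $X_b$, $b\in B$, be a holomorphic family of compact Riemann surfaces of genus $g$. We equip it with a canonical homology basis, a theta characteristic $\kappa$, and $N\ge1$ marked points $x_j$ with local coordinates $z_j$. The base $B$ is a connected complex manifold, which we shrink when needed. Let $E$ be a family of vector bundles of rank $n$ and degree $0$. Let $\nabla$ be a holomorphic family of meromorphic connections on $E$, with poles only at the $x_j$. We drop the index $j$ when working at one point.

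\begin{definition}\label{framed}
The family is \emph{framed} if the following data are given at each marked point.
\begin{itemize}
\item[(F1)] A formal fundamental solution
\begin{equation}\label{formal}
\widehat Y=F(z)\,R(z)\,z^{L}e^{Q(z)} .
\end{equation}
Here $F$ is a formal frame of $E$, that is, a power series with invertible constant term. The matrix $Q={\rm diag}(Q^1,\dots,Q^n)$ is a polynomial in $z^{-1/r}$ without constant term, and $[L,Q]=0$. The coefficients of $F,L,Q$ are holomorphic in $b$. The matrix $R\in GL_n(\C[z^{\pm1/r}])$ is independent of $b$, and for some constant matrix $P$
\begin{equation}\label{galois}
R(ze^{2\pi i})=R(z)P,\qquad Q(ze^{2\pi i})=P^{-1}Q(z)P,\qquad PL=LP .
\end{equation}
The formal monodromy is $\Lambda=e^{2\pi iL}P$.
\item[(F2)] Angles $\varphi_0<\dots<\varphi_{m+1}=\varphi_0+2\pi$ and flat frames $Y_0,\dots,Y_m$, holomorphic in $b$, with $Y_m(ze^{2\pi i})=Y_0(z)\Lambda$. We require $F_k:=Y_k(Rz^Le^Q)^{-1}\sim F$ as $z\to0$, uniformly in $b$, in an open sector containing $\varphi_k\le\arg z\le\varphi_{k+1}$.
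\end{itemize}
\end{definition}

No condition is placed on the spectrum or the Jordan form of $L$, or on coincidences among the $Q^a$. Every meromorphic connection of degree $0$ has a framing, and lies in a framed family in which the times and the monodromy data vary freely (Prop.~\ref{exist}). The systems of \cite{JMU,ILP,BK} have $g=0$ and $R=P=1$.

\paragraph{The Malgrange form.}
Let $Z\subset B$ be the theta divisor, where $H^0(X_b,E\otimes\kappa)\ne0$, and let $\vartheta=0$ be its local determinantal equation. We always assume $Z\neq B$. In Section~\ref{secMal} we use the Szeg\H o kernel to define a holomorphic 1-form $\Theta$ on $B\setminus Z$.

For $g=0$ the set $B\setminus Z$ is the locus where $E$ is trivial. There $\nabla=\pa_z-A(z)$, and
\begin{equation}\label{genus0}
\Theta=\sum_j\res_{x_j}\tr\big(A\,dF_j\,F_j^{-1}\big)\,dz-\sum_j H_j\,dt_j,\qquad H_j=\tfrac12\res_{t_j}\tr A^2\,dz .
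\end{equation}
Here $F_j$ is the formal frame at $x_j$, and $t_j$ are the finite poles. The local coordinates are $z-t_j$ and $1/z$, and $d$ acts on the coefficients of $F_j$. For the systems of \cite{ILP} and \cite{BK}, this is the form considered in those papers.

\paragraph{The form on the monodromy manifold.}
Fix a flat frame $\Psi$ near a base point, and write its continuation along a loop $\gamma$ as $\Psi M_\gamma^{-1}$. Choose standard generators of the fundamental group of the punctured surface. The loop around $x_j$ runs along a path to the ray $\arg z_j=\varphi_0$, turns clockwise, and comes back. Let $U_i,V_i$ be the monodromies of the handles. Define connection and Stokes matrices by $Y_0=\Psi C$ and $Y_{k-1}=Y_kS_k$. Then
\begin{equation}\label{word}
\prod_{i=1}^g U_iV_iU_i^{-1}V_i^{-1}\ \prod_{j=1}^N C_j\,\Lambda_j\,S_{j,m_j}\cdots S_{j,1}\,C_j^{-1}=1 .
\end{equation}
The monodromy map $\F$ sends $b$ to the tuple $(U_i,V_i,C_j,L_j,S_{j,k})$, taken modulo changes of $\Psi$. For a sequence of matrices put
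$$
\Omega(g_1,\dots,g_l)=\frac12\sum_{k=2}^l\tr\Big((g_1\cdots g_{k-1})^{-1}d(g_1\cdots g_{k-1})\wedge dg_k\,g_k^{-1}\Big).
$$
Let $\w$ be the sequence of letters in \eqref{word}, and define
\begin{equation}\label{omegaM}
\omega_\M=\frac1{2\pi i}\Big(\sum_j\varpi(L_j)-\Omega(\w)\Big),\qquad
\varpi(L)=-\frac12\tr\Big(dL\wedge\frac{\sinh(2\pi i\ad L)-2\pi i\ad L}{(\ad L)^2}\,dL\Big).
\end{equation}
The form $-\Omega(\w)$ is the quasi-Hamiltonian form of \cite{Bo3,BY}. The form $\varpi$ appears in \cite{Jef,AMM}, and it vanishes on diagonal matrices. For Fuchsian systems on the sphere with diagonal $L_j$, formula \eqref{omegaM} gives the form $\omega_\M$ of \cite{BK}.

\begin{thmintro}[see Thm.~\ref{thmdet} and Thm.~\ref{thmmon}]\label{main}
For every framed family with $Z\ne B$, the form $\Theta-d\log\vartheta$ is holomorphic on $B$, and
\begin{equation}\label{mainid}
d\Theta=\F^*\omega_\M .
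\end{equation}
\end{thmintro}

This is the Its--Lisovyy--Prokhorov conjecture in the strong form of \cite{BK}, where the exponents $L_j$ vary as well. The form $\omega_\M$ is symplectic on the non-resonant part of the monodromy manifold $\M$ (Thm.~\ref{nondeg}). The identity \eqref{mainid} holds at resonant points too.

\paragraph{Tau-function.}
Let $\theta_\M$ be a local holomorphic potential of $\omega_\M$, and define $\tau$ by $d\log\tau=\Theta-\F^*\theta_\M$.

\begin{thmintro}[see Thm.~\ref{thmtau}]
The function $\tau$ is holomorphic and its divisor is $Z$. Its logarithmic derivative along an isomonodromic deformation is the sum of residues \eqref{JMUg}. In genus zero this is the Jimbo--Miwa--Ueno formula.
\end{thmintro}

This extends the theorems of Malgrange \cite{Mal} and Palmer \cite{Pal} on the zeros of $\tau$.

\paragraph{Conjecture by A.~Its and A.~Prokhorov.}
Conjecture 2 of \cite{IP} states that $\Theta$ is the differential of the classical action plus that of a rational function. It is verified there for the Painlev\'e and Schlesinger equations. For a class of confluent systems, $\tau$ is related to the action in \cite{GMR}. The statement depends on the Darboux coordinates, as the substitution $p\mapsto p+1/q$ shows, so the problem is to find coordinates in which it holds.

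\begin{thmintro}[see Thm.~\ref{thmaction}]\label{introaction}
Consider rational systems with poles of arbitrary formal types, the pole at infinity being unramified, in the normalization of Section~\ref{secaction}. Their phase space has birational coordinates $(p,q,t)$ in which
$$
\Theta=\sum_i p_i\,dq_i-\sum_k\mathsf H_k\,dt_k+d\mathcal G ,
$$
with $\mathsf H_k$ and $\mathcal G$ rational. The isomonodromy equations are Hamilton's equations for the $\mathsf H_k$.
\end{thmintro}

The results and the sources of the methods are as follows.
\begin{enumerate}
\item We define $\Theta$ in any genus, find its poles, and write $d\Theta$ as a sum of residues (Sec.~\ref{secMal}). The use of finite rank traces goes back to \cite{Tate,BS}. For the connection defined by the Szeg\H o kernel see \cite{BZB}.
\item We show that $\F^*\omega_\M$ is the same sum of residues (Sec.~\ref{secmon}). This is a bilinear relation in the spirit of \cite{Kri,Wo}, organized by a central extension due to \v Severa \cite{Sev}.
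\item We deduce the non-degeneracy of $\omega_\M$ from \cite{BY}, give a logarithmic potential, and define $\tau$ (Secs.~\ref{secM} and \ref{sectau}). We do not construct analogues of the Fock--Goncharov charts used in \cite{BK}.
\item We prove Theorem~\ref{introaction} using Vergne's polarizations (Sec.~\ref{secaction}). Related triangular coordinates on orbits of $GL_n$ appear in \cite{BD}.
\end{enumerate}

\section{The Malgrange form in arbitrary genus}\label{secMal}

In this section the frames $F$ may be any formal frames depending holomorphically on $b$. A prime or $\pa$ denotes the derivative in $z$, and $d$ is the exterior derivative on $B$. We write $\sum\res$ for the sum of residues at the marked points, and omit $dz$.

\subsection{Szeg\H o kernel and definition of $\Theta$}

For $b\notin Z$ both cohomology groups of $E\otimes\kappa$ vanish. So there is a unique section $\mathcal S$ of $(E\otimes\kappa)\boxtimes(E^*\otimes\kappa)$ which is holomorphic off the diagonal and has the local form
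$$
\mathcal S(z,w)=\frac{1}{z-w}+K(z,w)
$$
with $K$ regular. It depends holomorphically on $b$. In a local frame write $\nabla=\pa-\sA$, and put
$$
\Gamma(z)=K(z,z),\qquad \sigma(z)=\tfrac12\tr(\pa_z-\pa_w)K\big|_{w=z}.
$$
Let $s_B$ be the Bergman projective connection: the normalized bidifferential of the second kind is $(z-w)^{-2}+\frac16s_B+\dots$. Define
\begin{equation}\label{AT}
A=\sA-\Gamma,\qquad T=\tfrac12\tr\sA^2-\tr(\sA\Gamma)+\sigma-\tfrac n{12}s_B .
\end{equation}

These are global objects. Indeed, for a flat frame $Y$ the kernel $Y(w)Y(z)^{-1}\mathcal S(z,w)$ does not depend on $Y$. Expanded about $(z+w)/2$, it equals $\frac1{z-w}-A+O(z-w)$, and its trace is
$$
\frac n{z-w}-\tr A+(z-w)\big(T+\tfrac n{12}s_B\big)+O\big((z-w)^2\big).
$$
Under a change of coordinate, $\sqrt{dz\,dw}/(z-w)$ acquires $\frac1{12}(z-w)$ times the Schwarzian derivative, and this is absorbed by $s_B$. Hence $A$ is a meromorphic 1-form with values in ${\rm End}\,E$, and $T$ is a meromorphic quadratic differential. Both have poles only at the $x_j$. Formulas \eqref{AT} also hold in formal frames.

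Let $\delta$ be a vector field on $B$. A \emph{lift} of $\delta$ consists of a vector field $\tilde\delta$ on the total space which projects to $\delta$, and an operator $D$ on $E$ with $D(fs)=\tilde\delta(f)s+fDs$. Both are meromorphic, with poles only at the marked points. Lifts exist locally on $B$, because the first cohomology of a bundle on $X_b$ vanishes after twisting by a large multiple of $\mathbf x=\sum x_j$. For the same reason a lift given on one fibre extends to nearby fibres. In the coordinates $(b,z)$ and the frame $F$, write
\begin{equation}\label{lift}
D=\delta+v\pa+u,\qquad D-v\nabla=\delta+\zeta,\qquad \zeta=u+v\sA .
\end{equation}
From now on $\sA,\Gamma,\sigma$ and $K$ are taken in the frames $F$.

\begin{definition}
The Malgrange form is
\begin{equation}\label{Theta}
\Theta(\delta)=\sum\res\big(\tr(A\zeta)-vT\big).
\end{equation}
\end{definition}

Two lifts differ by $\nabla_y+\phi$, where $y$ is a global meromorphic vector field on $X_b$ and $\phi$ is a global meromorphic endomorphism. This changes \eqref{Theta} by the sum of all residues of $\tr(A\phi)-yT$, which is zero. So $\Theta$ is well defined.

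For $g=0$ take a global frame. Then $\mathcal S=1/(z-w)$, the form $A$ is the coefficient of the system, and $T=\frac12\tr A^2$. Let $D$ be the derivative at fixed global $z$. Then $v=-\delta t_j$ and $F\zeta F^{-1}=\delta F\,F^{-1}-A\,\delta t_j$ at $t_j$, which gives \eqref{genus0}.

In \cite{ILP} one has $R=1$, and $F$ is differentiated at fixed global $z$. The two forms agree because $\res\tr(AF'F^{-1})=H_j$. To see this, take the trace of the square of $A-F'F^{-1}=F(Q'+L/z)F^{-1}$, and note that $\tr(Q'+L/z)^2$ has no residue.

\subsection{Poles along the theta divisor}

A lift acts on $E\otimes\kappa$, with $\tilde\delta$ acting on $\kappa$ by the Lie derivative. Locally this action is $\delta+a$, where $a=v\pa+\frac12v'+u$. Substituting \eqref{AT} in \eqref{Theta} gives
\begin{equation}\label{split}
\Theta(\delta)=I(a)-\langle a\rangle,
\end{equation}
where
$$
I(a)=\sum\res\Big(\tr\big(\sA u+\tfrac v2\sA^2\big)+\tfrac n{12}vs_B\Big),\qquad
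\langle a\rangle=\sum\res\big(\tr(\Gamma u)+v\sigma\big).
$$
The term $I(a)$ is holomorphic on $B$. We now express $\langle a\rangle$ as a trace.

Let $\Hc=\bigoplus_j\C((z_j))^n=\Hc_-\oplus\Hc_+$ be the splitting into principal parts and power series. Denote the blocks of $a$ by $a^{\pm\pm}$, so that $a^{-+}:\Hc_+\to\Hc_-$. This block has finite rank. Using the frames $F$, embed in $\Hc$ the space $W_b$ of sections of $E\otimes\kappa$ with poles only at $\mathbf x$.

Choose $k$ with $H^1(E\otimes\kappa(k\mathbf x))=0$ on all fibres. Let $\Hc_0\subset\Hc_-$ consist of the principal parts of order at most $k$. The spaces $H^0(E\otimes\kappa(k\mathbf x))$ form a bundle of rank $\dim\Hc_0$, which we trivialize by $\Hc_0$. For each monomial of $\Hc_-$ outside $\Hc_0$, choose a section, holomorphic in $b$, with that principal part modulo $\Hc_0$. These choices give isomorphisms
$$
\iota=\iota_-+\iota_+:\Hc_-\to W_b\qquad(b\in B),\qquad {\rm Im}(\iota_--1)\subset\Hc_0 .
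$$
The function $\vartheta=\det(\iota_-|_{\Hc_0})$ is the determinantal equation of $Z$.

The operator $D$ preserves sections with poles only at $\mathbf x$. Hence
\begin{equation}\label{defc}
\delta\iota+a\iota=\iota c
\end{equation}
for an operator $c$ on $\Hc_-$ whose matrix entries are holomorphic on $B$.

\begin{lemma}\label{trace}
The image of $c-a^{--}$ lies in a fixed finite-dimensional space, and
$$
\langle a\rangle=\Tr(c-a^{--})-\delta\log\vartheta .
$$
\end{lemma}

\begin{proof}
The $\Hc_-$-component of \eqref{defc} is
\begin{equation}\label{minus}
\delta\iota_-+a^{--}\iota_-+a^{-+}\iota_+=\iota_-c .
\end{equation}
Thus $c-a^{--}=\delta\iota_-+a^{--}(\iota_--1)+a^{-+}\iota_+-(\iota_--1)c$, which proves the first claim.

Off $Z$, multiply \eqref{minus} by $\iota_-^{-1}$ on the right. The operator $\iota_-c\iota_-^{-1}-c=[\iota_--1,c\iota_-^{-1}]$ is a commutator with a finite rank operator, so its trace is zero. Therefore
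$$
\Tr(a^{-+}\iota_+\iota_-^{-1})=\Tr(c-a^{--})-\delta\log\vartheta .
$$
The section with principal part $f$ is $\sum\res_w\mathcal S(\cdot,w)f(w)$. So the $j$-th diagonal block of $\iota_+\iota_-^{-1}$ is $f\mapsto\res_wK(z,w)f(w)$. Expanding $K$ in powers of $z$, we find
$$
\Tr(a^{-+}\iota_+\iota_-^{-1})=\sum\res\tr\big(v\pa_zK+\tfrac12v'K+uK\big)\big|_{w=z}.
$$
Integration by parts in the middle term gives $\langle a\rangle$.
\end{proof}

\subsection{The exterior derivative}

Choose lifts of the coordinate vector fields, so that $\zeta$ becomes a 1-form on $B$. Put $\nabla\zeta=\zeta'-[\sA,\zeta]$.

\begin{theorem}\label{thmdet}
The form $\Theta-d\log\vartheta$ is holomorphic on $B$, and
\begin{equation}\label{dTheta}
d\Theta=-\sum\res\tr\big(\tfrac12\,\zeta\wedge\nabla\zeta+\zeta\wedge d\sA\big).
\end{equation}
\end{theorem}

\begin{proof}
The first claim follows from \eqref{split} and Lemma~\ref{trace}.

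Let $\delta_1,\delta_2$ be commuting vector fields. Then $[D_1,D_2]$ is a lift of $0$, with local data
$$
v_{12}=\delta_1v_2-\delta_2v_1+v_1v_2'-v_2v_1',\qquad
u_{12}=\delta_1u_2-\delta_2u_1+v_1u_2'-v_2u_1'+[u_1,u_2].
$$
Its operators in \eqref{defc} are $a_{12}=\delta_1a_2-\delta_2a_1+[a_1,a_2]$ and $c_{12}=\delta_1c_2-\delta_2c_1+[c_1,c_2]$. Since $c_i-a_i^{--}$ has finite rank, $\Tr([c_1,c_2]-[a_1^{--},a_2^{--}])=0$. Lemma~\ref{trace} therefore gives
\begin{equation}\label{curv}
\delta_1\langle a_2\rangle-\delta_2\langle a_1\rangle=\langle a_{12}\rangle+\Tr\big(a_1^{-+}a_2^{+-}-a_2^{-+}a_1^{+-}\big).
\end{equation}
The last trace equals
\begin{equation}\label{cocycle}
\sum\res\big(\tr(u_1u_2')+\tfrac n{12}v_1v_2'''\big).
\end{equation}
It suffices to check this on monomial operators of degrees $-l$ and $l>0$. There it reduces to the fact that $\sum_{i=1}^l(\frac{l+1}2-i)^e$ equals $l$, $0$ and $(l^3-l)/12$ for $e=0,1,2$.

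Since $\Theta$ vanishes on lifts of $0$, we have $\langle a_{12}\rangle=I(a_{12})$. Insert this, \eqref{curv} and \eqref{cocycle} into the derivative of \eqref{split}. The terms $\delta_iu_j$ and $\delta_iv_j$ cancel, leaving
\begin{align*}
d\Theta(\delta_1,\delta_2)={}&\sum\res\tr(\zeta_2\,\delta_1\sA-\zeta_1\,\delta_2\sA)+\tfrac n{12}\mathcal V\\
&-\sum\res\tr\Big(u_1u_2'+\sA\big(v_1u_2'-v_2u_1'+[u_1,u_2]\big)+\tfrac12(v_1v_2'-v_2v_1')\sA^2\Big),
\end{align*}
where
$$
\mathcal V=\sum\res\big(v_2\,\delta_1s_B-v_1\,\delta_2s_B-(v_1v_2'-v_2v_1')s_B-v_1v_2'''\big).
$$
By \eqref{lift} and integration by parts, the second line equals $-\sum\res\tr(\zeta_1\nabla\zeta_2)$. This proves \eqref{dTheta} up to the term $\frac n{12}\mathcal V$.

The quantity $\mathcal V$ does not depend on $E$, $\nabla$ or $\kappa$. To compute it, take the trivial line bundle with the trivial connection, $F=1$ and $u=0$. Choose an even characteristic whose theta constant $\theta(0)$ is nonzero at the given point of $B$; one always exists. Then $\zeta=0$, so $d\Theta(\delta_1,\delta_2)=\mathcal V/12$.

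Let $\omega_a$ be the normalized holomorphic differentials and $\Pi$ the period matrix. Fay's identity \cite[Cor.~2.12]{Fay} says that $\mathcal S^2$ is the normalized bidifferential plus $\sum\pa_a\pa_b\log\theta(0)\,\omega_a(z)\omega_b(w)$. This identity and Rauch's variational formula read
$$
T=\frac12\sum_{a,b}\frac{\pa_a\pa_b\theta(0)}{\theta(0)}\,\omega_a\omega_b,\qquad
\delta\Pi_{ab}=-2\pi i\sum\res(v\,\omega_a\omega_b).
$$
The heat equation $d\theta=\frac1{4\pi i}\sum\pa_a\pa_b\theta\,d\Pi_{ab}$ now gives $\Theta=d\log\theta(0)$. For $g=0$ we simply have $T=0$. In both cases $\Theta$ is closed, so $\mathcal V=0$.
\end{proof}

\section{Monodromy symplectomorphism via bilinear relations}\label{secmon}

We return to framed families. At a marked point put
$$
G=FR,\qquad \E=z^Le^Q,\qquad A_0=\E'\E^{-1}=Q'+L/z,\qquad \xi=G^{-1}(D-v\nabla)G=R^{-1}\zeta R,
$$
and $\nabla_0\xi=\xi'-[A_0,\xi]$. Since $B$ is connected, each entry $L_{ab}$ vanishes identically unless $Q^a\equiv Q^b$. Hence $L$ and $dL$ commute with $Q$ and $dQ$.

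\begin{theorem}\label{thmmon}
For every framed family,
\begin{equation}\label{resM}
\F^*\omega_\M=-\sum\res\tr\big(\tfrac12\,\xi\wedge\nabla_0\xi+\xi\wedge dA_0\big).
\end{equation}
\end{theorem}

We have $\sA=R'R^{-1}+RA_0R^{-1}$ and $dR=0$. So the right-hand sides of \eqref{dTheta} and \eqref{resM} coincide, and Theorem~\ref{main} follows from Theorems \ref{thmdet} and \ref{thmmon}. The next two subsections prove Theorem~\ref{thmmon}.

\subsection{A cocycle on paths}

Pairs consisting of an invertible matrix function and a 2-form make up a group \cite{Sev}, with product
\begin{equation}\label{ext}
(g_1,\alpha_1)(g_2,\alpha_2)=\big(g_1g_2,\ \alpha_1+\alpha_2+\Omega(g_1,g_2)\big).
\end{equation}
The pairs $(1,\alpha)$ are central, and $(g,\alpha)^{-1}=(g^{-1},-\alpha)$. The product of $(g_1,0),\dots,(g_l,0)$ has second component $\Omega(g_1,\dots,g_l)$.

To a flat frame $Y$ attach $\eta_Y=Y^{-1}DY$. This is a matrix 1-form on $B$ which depends holomorphically on a point of the punctured surface. For $M=M(b)$,
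\begin{equation}\label{etaM}
\eta_{YM}=M^{-1}\big(\eta_Y+dM\,M^{-1}\big)M .
\end{equation}
Consider a path $\gamma$ ending at $y$, with flat frames chosen at both ends. Let $Y$ be the initial frame continued along $\gamma$, and write the final frame as $YM_\gamma$. Put
$$
J_\gamma=\frac12\int_\gamma\tr(\eta_Y\wedge\eta_Y')\,dz-\frac12\tr\big(\eta_Y(y)\wedge dM_\gamma\,M_\gamma^{-1}\big).
$$

\begin{lemma}\label{hom}
The pair $(M_\gamma,J_\gamma)$ depends only on the homotopy class of $\gamma$. It is multiplicative for the product \eqref{ext}.
\end{lemma}

\begin{proof}
Homotopy invariance is Cauchy's theorem. Let $\gamma_1$, ending at $y_1$, be followed by $\gamma_2$, ending at $y_2$. Put $\eta=\eta_Y$, $\mu_1=dM_1M_1^{-1}$ and $\mu_2=M_1\,dM_2\,M_2^{-1}M_1^{-1}$. By \eqref{etaM},
$$
2J_{\gamma_2}=\int_{\gamma_2}\tr(\eta\wedge\eta')\,dz+\tr\big(\mu_1\wedge(\eta(y_2)-\eta(y_1))\big)-\tr\big((\eta(y_2)+\mu_1)\wedge\mu_2\big).
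$$
Adding $2J_{\gamma_1}$ gives $2J_{\gamma_1\gamma_2}-\tr(\mu_1\wedge\mu_2)$, and $\tr(\mu_1\wedge\mu_2)=2\Omega(M_1,M_2)$.
\end{proof}

Apply the lemma to the contractible loop \eqref{word}, cutting the loop around each $x_j$ as follows. First go to $z_0=\epsilon e^{i\varphi_0}$, ending with the frame $Y_0$. Then change the frame to $Y_m=Y_0\Lambda$. Then run clockwise around $|z|=\epsilon$, changing $Y_k$ to $Y_{k-1}$ at $z_k=\epsilon e^{i\varphi_k}$. Finally return to the base point. The matrices of these pieces are $C,\Lambda,S_m,\dots,S_1,C^{-1}$.

The handles and the connecting paths are traversed once in each direction, so their forms $J$ cancel. Hence
\begin{equation}\label{bilinear}
\Omega(\w)=\sum_j\mathcal J_j .
\end{equation}
Here, with $\eta_k=\eta_{Y_k}$ and $\mu=d\Lambda\,\Lambda^{-1}$,
\begin{equation}\label{Jloc}
2\mathcal J=\tr\big(\eta_0(z_0)\wedge\mu\big)+\sum_{k=0}^m\int_{z_k}^{z_{k+1}}\tr(\eta_k\wedge\eta_k')\,dz+\sum_{k=1}^m\tr\big(\eta_k(z_k)\wedge dS_k\,S_k^{-1}\big).
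\end{equation}

\subsection{Contribution of a singular point}

We let $\epsilon\to0$ in \eqref{Jloc}. Since $\nabla Y_k=0$, we may compute $\eta_k$ with $D-v\nabla$ in place of $D$. This gives
$$
\eta_k=\tilde\xi_k+\psi,\qquad \tilde\xi_k=\E^{-1}\xi_k\E,\qquad \psi=\E^{-1}d\E,
$$
where $\xi_k$ is defined like $\xi$ with $F_k$ in place of $F$. By Cauchy's estimates the expansions in (F2) can be differentiated in $z$ and $b$, so $\xi_k\sim\xi$. Both $\xi_k$ and $d\E\,\E^{-1}$ grow at most like a power of $1/|z|$.

By (F2), $\E S_k\E^{-1}=1+O(z^\infty)$ near the $k$-th ray. Differentiating in $b$ gives $\E\,dS_k\,S_k^{-1}\E^{-1}=O(z^\infty)$. So the last sum in \eqref{Jloc} is $O(\epsilon^\infty)$.

Next, $\psi'=\E^{-1}dA_0\,\E$ and $\tilde\xi_k'=\E^{-1}(\nabla_0\xi_k)\E$. Therefore
\begin{equation}\label{three}
\tr(\eta_k\wedge\eta_k')=\tr\big(\xi_k\wedge\nabla_0\xi_k+2\,\xi_k\wedge dA_0\big)+\pa\tr(\psi\wedge\tilde\xi_k)+\tr(\psi\wedge\psi').
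\end{equation}
We treat the three terms in turn.

The first term has the same asymptotic series in every sector. By \eqref{galois} this series contains only integer powers of $z$. Its integral tends to $2\pi i$ times the formal residue.

For the second term, note that $\tr(\psi\wedge\tilde\xi_k)=\tr(d\E\,\E^{-1}\wedge\xi_k)$. Its jumps at $z_1,\dots,z_m$ are thus $O(\epsilon^\infty)$. From $\E(ze^{2\pi i})=P^{-1}\E(z)\Lambda$ we get
\begin{equation}\label{quasi}
\psi(ze^{2\pi i})=\Lambda^{-1}(\psi(z)+\mu)\Lambda,\qquad \tilde\xi_m(ze^{2\pi i})=\Lambda^{-1}\tilde\xi_0(z)\Lambda .
\end{equation}
So the integral of the second term is $\tr(\mu\wedge\tilde\xi_0(z_0))+O(\epsilon^\infty)$. This cancels the part of $\tr(\eta_0(z_0)\wedge\mu)$ which contains $\tilde\xi_0$.

What remains of $2\mathcal J$ is
\begin{equation}\label{rest}
\tr\big(\psi(z_0)\wedge\mu\big)+\int_{z_0}^{z_0e^{2\pi i}}\tr(\psi\wedge\psi')\,dz,\qquad \psi=z^{-L}d(z^L)+dQ .
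\end{equation}
This expression is defined for all $z_0\neq0$. By \eqref{quasi} its derivative in $z_0$ is zero, and the same holds when $Q$ is replaced by $0$. Since $L$ commutes with $dQ$, the terms containing $dQ$ are finite combinations of $z_0^{-\nu}\log^lz_0$ with $\nu>0$. Their sum is constant and tends to $0$ as $z_0\to\infty$, so it vanishes.

Now put $Q=0$, $z_0=1$ and $\lambda_s=e^{-sL}d(e^{sL})=\int_0^se^{-s'\ad L}dL\,ds'$. Then \eqref{rest} becomes
\begin{equation}\label{varpi}
\int_0^{2\pi i}\tr(\lambda_s\wedge\pa_s\lambda_s)\,ds
=-\int_0^{2\pi i}\!\!\int_0^s\tr\big(dL\wedge\sinh((s-s')\ad L)\,dL\big)\,ds'\,ds=2\varpi(L).
\end{equation}
Altogether,
$$
\lim_{\epsilon\to0}\mathcal J=2\pi i\res\tr\big(\tfrac12\xi\wedge\nabla_0\xi+\xi\wedge dA_0\big)+\varpi(L).
$$
With \eqref{bilinear} and \eqref{omegaM}, this proves Theorem~\ref{thmmon}, and hence Theorem~\ref{main}.\qed

\begin{remark}
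The proofs of Theorems \ref{thmdet} and \ref{thmmon} also allow $R$ to depend on $b$. With $\rho=R^{-1}dR$ one then has $\xi=R^{-1}\zeta R+\rho$ and $R^{-1}d\sA\,R=dA_0+\nabla_0\rho$. The right-hand side of \eqref{mainid} acquires the local term $\sum\res\tr(\frac12\rho\wedge\nabla_0\rho+\rho\wedge dA_0)$.
\end{remark}

\subsection{Existence of framed families}

A ray is \emph{singular} if the leading term of some $Q^a-Q^b$ is real and negative on it. The corresponding elementary matrices $E_{ab}$ span the Lie algebra of a unipotent group, the \emph{Stokes group} of the ray. Let $\mathfrak h$ be the centralizer of $Q$ in $\mathfrak{gl}_n$, and put
$$
\mathfrak g_\nu=\{X:\ P^{-1}XP=e^{2\pi i\nu}X\}\quad(\nu\in\tfrac1r\Z),\qquad \mathfrak l=\mathfrak h\cap\mathfrak g_0 .
$$
We call $L\in\mathfrak l$ \emph{non-resonant} if $\nu-\ad L$ is invertible on $\mathfrak h\cap\mathfrak g_\nu$ for every $\nu\ne0$.

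The \emph{monodromy manifold} $\M$ is the space of solutions of \eqref{word}, modulo changes of $\Psi$, with $L_j\in\mathfrak l_j$ and with $S_{j,k}$ in the Stokes group of the $k$-th singular ray. It may be singular at resonant points. A \emph{space of times} $\mathcal T$ is a germ of deformation of $(X,x_j,z_j,Q_j)$ which preserves \eqref{galois} and the pole orders of all $Q_j^a-Q_j^b$.

We use two classical facts about a single connection \cite{BJL,LR}.
\begin{enumerate}
\item Formally, it is a sum of direct images, under maps $z=w^r$, of connections with fundamental solution $z^{L}e^{q(w)}$, where $q$ is scalar. This gives \eqref{formal}, and $L$ can be chosen non-resonant. For one summand, $R$ is the Vandermonde matrix of the branches of $w$ and $P$ is a cyclic permutation. The remaining formal gauge transformation is absorbed in $F$ and $R$, since $GL_n(\C((z)))=GL_n(\C[[z]])\,GL_n(\C[z^{\pm1}])$.
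\item Given \eqref{formal}, there are unique frames as in (F2) such that $\varphi_1,\dots,\varphi_m$ are the singular directions and each $S_k$ lies in its Stokes group.
\end{enumerate}

\begin{proposition}\label{exist}
Fix a connection framed in this way. Let $B\to\mathcal T\times\M$ be a germ of holomorphic map through its data. Then the connection extends to a framed family over $B$ with these times and monodromy data.
\end{proposition}

\begin{proof}
We follow the gluing argument of Malgrange and Sibuya. The monodromy data define a flat bundle on the punctured surfaces, with frames $Y_k$. We must extend it over each marked point.

Put $g_k=(R\E)S_k(R\E)^{-1}$. Then $g_k-1$ is exponentially small in a thin sector around the $k$-th ray, uniformly for $b$ near the base point $b_0$. Let $\chi(\arg z)$ be a smooth function passing from $1$ to $0$ inside this sector. There put
$$
f_k=\exp(-\chi\log g_k),\qquad f_{k-1}=\exp((1-\chi)\log g_k),
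$$
and put $f_k=1$ between the thin sectors. Then $f_{k-1}=f_kg_k$. So the forms $\bar\pa f_k\,f_k^{-1}$ define one smooth form $\alpha$ on the disc. It vanishes to infinite order at $z=0$ and is holomorphic in $b$.

The operator $\bar\pa-\alpha$ is thus integrable in $(z,b)$. By the Koszul--Malgrange theorem \cite{KM}, there is a smooth invertible $\Phi$ near $(0,b_0)$, holomorphic in $b$, with $\bar\pa\Phi=\alpha\Phi$. Its Taylor series at $z=0$ contains no $\bar z$.

The matrices $F_k=\Phi^{-1}f_k$ are holomorphic and have a common asymptotic series. The matrices $F_kR\E$ have the same transition matrices as the $Y_k$. Identifying $Y_k$ with $F_kR\E$ extends the bundle. The connection matrix is single-valued and has moderate growth, so it is meromorphic. At $b_0$ the new and the original trivializations differ by a holomorphic matrix which is bounded together with its inverse. So the two extensions agree there.
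\end{proof}

\section{Symplectic form and potential on the monodromy manifold}\label{secM}

Let $\mathbf H_j\subset GL_n$ be the centralizer of $Q_j$. Define $\mathcal N$ like $\M$, but with arbitrary $\Lambda_j\in\mathbf H_jP_j$ in place of the $L_j$. An element $k\in\mathbf H_j$ acts on $\mathcal N$ by
\begin{equation}\label{action}
C_j\mapsto C_jk^{-1},\qquad \Lambda_j\mapsto k\Lambda_jk^{-1},\qquad S_{j,l}\mapsto kS_{j,l}k^{-1}.
\end{equation}
By \cite[Thm.~1]{BY} (see \cite{Bo3} for $P_j=1$), $\mathcal N$ is a smooth twisted quasi-Hamiltonian space with moment map $(\Lambda_j^{-1})$. Its 2-form is $-\Omega(\w)$. Indeed, the blocks of the word \eqref{word} give the forms of the doubles and of the fission spaces, and \eqref{ext} supplies the fusion terms. We use only the smoothness of $\mathcal N$ and the axiom
\begin{equation}\label{QH}
\ker\Omega(\w)\cap\bigcap_j\ker d\Lambda_j=0 .
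\end{equation}

\begin{theorem}\label{nondeg}
The non-resonant part of $\M$ is smooth, and $\omega_\M$ is symplectic on it.
\end{theorem}

\begin{proof}
Put $\chi(g)=\frac16\tr(g^{-1}dg)^3$. Then $d\Omega(g_1,g_2)=\chi(g_1)+\chi(g_2)-\chi(g_1g_2)$, and $\chi$ vanishes on unipotent groups. So $d\Omega(\w)=\sum\chi(\Lambda_j)$. By \eqref{varpi} and $d\lambda_s=-\lambda_s\wedge\lambda_s$, we have $d\varpi(L)=\chi(\Lambda)$. Hence $\omega_\M$ is closed.

Under \eqref{action} with variable $k$, the form $\Omega(\w)$ changes by $-\Omega(k,\Lambda_j,k^{-1})$. This follows from \eqref{ext}, because $\Omega(k,S,k^{-1})=0$ for a Stokes matrix $S$. So the vector field generated by $X\in\mathfrak h_j$ satisfies
\begin{equation}\label{moment}
i_X\Omega(\w)=-\tfrac12\tr\big(X(\Lambda_j^{-1}d\Lambda_j+d\Lambda_j\,\Lambda_j^{-1})\big).
\end{equation}
On $\M$ the right-hand side is $-\tr\big(X\frac{\sinh(2\pi i\ad L_j)}{\ad L_j}dL_j\big)$. For $X\in\mathfrak l_j$ the field lifts to $\M$, acting on $L_j$ by conjugation. Then \eqref{omegaM} gives
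\begin{equation}\label{momentM}
i_X\omega_\M=\tr(X\,dL_j).
\end{equation}

At a non-resonant point, $L\mapsto e^{2\pi iL}$ is a local isomorphism from $\mathfrak l$ to the centralizer $\mathbf H^P$ of $P$ in $\mathbf H$. Also $\Ad\Lambda-1$ is invertible on the orthogonal complement $\mathfrak l^\perp$ of $\mathfrak l$ in $\mathfrak h$. So $\M$ is locally the submanifold of $\mathcal N$ cut out transversally by the conditions $\Lambda_j\in\mathbf H_j^{P_j}P_j$. Moreover, $T\mathcal N$ is spanned by $T\M$ and the fields generated by the $\mathfrak l_j^\perp$.

Let $y$ lie in the kernel of $\omega_\M$. By \eqref{momentM}, $dL_j(y)=0$ for all $j$. Hence $d\Lambda_j(y)=0$, and $y$ is $\Omega(\w)$-orthogonal to $T\M$. By \eqref{moment} it is also orthogonal to the fields generated by the $\mathfrak h_j$. So $y=0$ by \eqref{QH}.
\end{proof}

For fixed times one can take $v=0$, and $\Theta$ becomes the Liouville form $\theta_{\mathcal A}=\sum\res\tr(A\zeta)$. By Theorems \ref{main} and \ref{nondeg} and Proposition~\ref{exist}, $d\theta_{\mathcal A}$ is a symplectic form on the space of non-resonant framed connections off the theta divisor. The monodromy map is a local symplectomorphism from this space to $\M$.

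When the exponents are diagonal, as in \cite{BK}, Gaussian elimination produces a potential. The argument is Steinberg's \cite{St}.

\begin{proposition}\label{logpot}
Let the $P_j$ be monomial matrices, and restrict to diagonal $L_j$. On each irreducible component of this locus there are rational functions $f_i,g_i$ of the entries of the matrices in \eqref{word} such that $\theta_\M=\frac1{4\pi i}\sum\log f_i\;d\log g_i$ is a potential of $\omega_\M$, away from the zeros and poles of these functions.
\end{proposition}

\begin{proof}
Here $\varpi=0$. We work in the group \eqref{ext} over the field of rational functions, modulo the central subgroup $\mathcal Z$ generated by the forms $\frac12d\log f\wedge d\log g$. It suffices to show that $\Omega(\w)\in\mathcal Z$.

Write $\hat g=(g,0)$. Modulo $\mathcal Z$, the map $g\mapsto\hat g$ is multiplicative on upper triangular matrices. It also respects multiplication by constant matrices, and products of matrices which depend on a single function.

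Consider the set of products $\hat b\hat w\hat b'$, with $b,b'$ upper triangular and $w$ a permutation. We claim that it is a group. We need only check stability under left multiplication by a transposition $(i,i+1)$. This reduces to the case $b=1+fE_{i,i+1}$ with $f\neq0$. If $w^{-1}bw$ is upper triangular the claim is clear. Otherwise use
$$
\begin{pmatrix}0&1\\1&f\end{pmatrix}=\begin{pmatrix}-1/f&1\\0&f\end{pmatrix}\begin{pmatrix}1&0\\1/f&1\end{pmatrix}
$$
and move the last factor through $w$.

This group contains $\hat\Lambda_j$ and $\hat S_{j,k}$. By the Bruhat decomposition it contains lifts of $U_i,V_i,C_j$. The choice of these lifts does not affect the product \eqref{word}, since each of these letters occurs with its inverse. So the group contains $(1,\Omega(\w))$. Finally, $bwb'=1$ forces $w=1$ and $b'=b^{-1}$. Hence $\Omega(\w)\in\mathcal Z$.
\end{proof}

\section{The tau-function and its divisor}\label{sectau}

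\begin{definition}
Let $\F$ take values in a manifold of monodromy data on which $\omega_\M=d\theta_\M$, with $\theta_\M$ holomorphic. The tau-function is defined locally, up to a constant factor, by
\begin{equation}\label{deftau}
d\log\tau=\Theta-\F^*\theta_\M .
\end{equation}
\end{definition}

For fixed times the right-hand side is $\theta_{\mathcal A}-\F^*\theta_\M$, so $\log\tau$ is the generating function of the monodromy map. Call a tangent vector \emph{isomonodromic} if it annihilates the monodromy data. Let $\nabla^{\mathcal S}=\nabla+A$ be the holomorphic connection $\pa-\Gamma$ defined by the Szeg\H o kernel.

\begin{theorem}\label{thmtau}
Equation \eqref{deftau} defines a holomorphic function with divisor $Z$. For an isomonodromic vector $\delta$,
\begin{equation}\label{JMUg}
\delta\log\tau=-\sum\res\Big(\tr\big(G^{-1}(\nabla^{\mathcal S}G)\,\delta Q\big)+vT\Big).
\end{equation}
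\end{theorem}

\begin{proof}
By Theorem~\ref{main}, the form $\Theta-d\log\vartheta-\F^*\theta_\M$ is closed and holomorphic. So $\tau$ is $\vartheta$ times the exponential of a holomorphic function.

Let $\delta$ be isomonodromic. By \eqref{etaM}, $(D\Psi)\Psi^{-1}$ is single-valued and equals $(DY_k)Y_k^{-1}$ in each sector. It has moderate growth, so it is a meromorphic endomorphism. Subtracting it from $D$ gives a lift with $\eta=0$. Since $\delta L=0$, this lift satisfies
\begin{equation}\label{iso}
\xi(\delta)=-\delta Q .
\end{equation}
From $\nabla(G\E)=0$ we get $G^{-1}AG=G^{-1}\nabla^{\mathcal S}G+A_0$. Also $\res\tr(A_0\,\delta Q)=0$. Substituting these in \eqref{Theta} gives \eqref{JMUg}.
\end{proof}

For $g=0$, formula \eqref{JMUg} reads $\delta\log\tau=-\sum\res\tr(G^{-1}G'\,\delta Q)+\sum H_j\,\delta t_j$. This is the formula of \cite{JMU}, now valid for all formal types. For the trivial connection of rank one, the proof of Theorem~\ref{thmdet} shows that $\tau$ is the theta constant of $\kappa$.

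\section{Classical action and the Its--Prokhorov conjecture}\label{secaction}

\subsection{The phase space}

Let $g=0$, and let one marked point be $\infty$. We take $R_j=z^{\Delta_j}$, where $\Delta_j$ is diagonalizable with eigenvalues in $[0,1)\cap\frac1r\Z$. Every $P_j$ has the form $e^{2\pi i\Delta_j}$, so this does not restrict the formal type. We assume $\Delta_\infty=0$ and normalize $F_\infty(0)=1$.

Each $Q_j$ ranges over a linear space of diagonal polynomials satisfying \eqref{galois}. We keep to the Zariski open set where all $Q_j^a-Q_j^b$ have their generic pole order. The times $t=(t_k)$ now comprise the finite poles and linear coordinates on these spaces.

Let $\At$ be the space of rational systems $\Psi'=A(z)\Psi$ equipped with such formal solutions \eqref{formal}, with non-resonant $L_j$. The non-Fuchsian systems of \cite{JMU,IP}, with an irregular pole at infinity, are a special case. For them take $\Delta=0$ at the irregular poles. At a Fuchsian pole take $Q=0$ and a diagonal $\Delta$ with distinct eigenvalues. Then $\Delta+L$ is the usual diagonal exponent.

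\begin{theorem}\label{thmaction}
There are coordinates $(p,q,t)$ on a dense open subset of $\At$, birationally related to the times and the coefficients of $A$ and $F_j$, such that
\begin{equation}\label{act}
\Theta=\sum_ip_i\,dq_i-\sum_k\mathsf H_k\,dt_k+d\mathcal G
\end{equation}
with $\mathsf H_k$ and $\mathcal G$ rational. The isomonodromy equations are
$$
\frac{\pa q_i}{\pa t_k}=\frac{\pa\mathsf H_k}{\pa p_i},\qquad \frac{\pa p_i}{\pa t_k}=-\frac{\pa\mathsf H_k}{\pa q_i}.
$$
\end{theorem}

We first describe $\At$ pole by pole. Let $\mathfrak L=z^{-\Delta}\mathfrak{gl}_n((z))z^\Delta$. It consists of the series $\sum X_\nu z^\nu$ with $X_\nu\in\mathfrak g_\nu$. Let $\mathfrak u$ be its part of positive degree, and $\mathcal U=\exp\mathfrak u$. Let $\mathsf P\subset GL_n$ be the parabolic subgroup whose Lie algebra $\mathfrak p$ is the sum of the non-negative eigenspaces of $\ad\Delta$. Then
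\begin{equation}\label{decomp}
\mathfrak{gl}_n[[z]]=\mathfrak p\oplus z^\Delta\mathfrak u\,z^{-\Delta}.
\end{equation}
A generic frame factors uniquely as $F=\beta\,z^\Delta\phi\,z^{-\Delta}$, with $\beta\in\mathsf P$ and $\phi\in\mathcal U$. Put $\mathsf Y=z^{-\Delta}\beta^{-1}A\beta z^\Delta-\Delta/z$. Then \eqref{formal} is a solution if and only if
\begin{equation}\label{gauge}
\mathsf Y=\phi'\phi^{-1}+\phi\,(Q'+L/z)\,\phi^{-1}.
\end{equation}
Under the pairing $\res\tr$, every element of $z^{-1}\mathfrak L$ defines a functional on $\mathfrak u$. Let $\ell$ be the functional defined by $Q'$, and let $O$ be its coadjoint orbit.

\begin{lemma}\label{reduction}
Equation \eqref{gauge} implies $\mathsf Y|_{\mathfrak u}\in O$. Conversely, every $\mathsf Y$ with this property determines an element $L\in\mathfrak l$. If this element is non-resonant, then \eqref{gauge} has a unique solution $(\phi,L)$. Its coefficients are rational functions of those of $\mathsf Y$ and $Q$.
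\end{lemma}

\begin{proof}
The series $\phi'\phi^{-1}$ and $L/z$ annihilate $\mathfrak u$. So gauge transformations act on functionals by the coadjoint action, which gives the first claim.

Conversely, after a gauge transformation we may assume $\mathsf Y=Q'+O(1/z)$. This transformation can be chosen rationally, because orbit maps of unipotent groups have algebraic sections over their field of definition. Write $\mathfrak{gl}_n=\mathfrak h\oplus\bigoplus_{k>0}\mathfrak n_k$, where $\mathfrak n_k$ is spanned by the $E_{ab}$ for which $Q^a-Q^b$ has a pole of order $k$. These summands are stable under $\Ad P$. Let $L$ be the $\mathfrak h$-component of the coefficient of $1/z$.

Remove the other terms $Xz^{\nu-1}$ in order of increasing $\nu\ge0$. For $X\in\mathfrak n_k$ use a gauge transformation $\exp(\tilde Xz^{\nu+k})$. This works because the coefficient of $z^{-k}$ in $\ad Q$ is invertible on $\mathfrak n_k$. For $X\in\mathfrak h$ and $\nu>0$ use $\exp(\tilde Xz^\nu)$, which works by non-resonance. Each step is rational, and its other effects are of higher order.

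For uniqueness, suppose $\phi'=[Q',\phi]+(\tilde L\phi-\phi L)/z$ with $\phi\in\mathcal U$. The lowest order terms show that the $\mathfrak n_k$-components of $\phi$ vanish. Then $\tilde L=L$, and non-resonance gives $\phi=1$.
\end{proof}

The principal part of $A$ at a finite pole is a functional on $\mathfrak{gl}_n[[z]]$. By \eqref{decomp}, for given $\beta$ it amounts to a covector $\pi\in\mathfrak p^*$, given by $\pi(X)=\tr(X\res A)$, together with $\mathsf Y|_{\mathfrak u}$. At infinity $\beta=1$, and $\mathsf Y|_{\mathfrak u}$ is equivalent to the polynomial part of $A$. These data determine $A$ and are subject to no relation. So by Lemma~\ref{reduction}, the fibre of $\At$ over $t$ is birationally
\begin{equation}\label{product}
O_\infty\times\prod_{j\ne\infty}\big(T^*\mathsf P_j\times O_j\big).
\end{equation}
Non-resonance is a generic condition on the total space. Indeed, a suitable $\pi_j$ makes $L_j$ zero at a finite pole, and $L_\infty$ is small when all principal parts are small and $\mathsf Y_\infty|_{\mathfrak u}=\ell_\infty$.

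\subsection{Darboux coordinates}

\begin{proof}[Proof of Theorem~\ref{thmaction}]
By \eqref{gauge}, the contribution of a pole to the first sum in \eqref{genus0} is
\begin{equation}\label{local}
\res\tr(A\,dF\,F^{-1})=\pi(d\beta\,\beta^{-1})+\ell(\phi^{-1}d\phi).
\end{equation}
The first term is the Liouville form of $T^*\mathsf P$. It equals $\sum p\,dq$, where $q$ are linear coordinates on $\mathfrak p\supset\mathsf P$.

In the second term we may replace $\mathcal U$ by a finite-dimensional quotient on which $\ell$ is defined. We use two standard facts on nilpotent Lie algebras \cite[Ch.~1]{CG}. Their constructions are algebraic, and we apply them over the field $\C(t)$.
\begin{itemize}
\item There is a subalgebra $\mathfrak m$ which is maximal isotropic for the form $\ell([\cdot,\cdot])$. This is Vergne's polarization.
\item There is a basis $e_1,\dots,e_l$ of a complement to $\mathfrak m$ such that every $\phi$ is uniquely $s(q)e^y$, with $s(q)=e^{q_le_l}\cdots e^{q_1e_1}$ and $y\in\mathfrak m$. Both $q$ and $y$ are polynomial in $\phi$.
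\end{itemize}
The $\exp\mathfrak m$-orbit of $\ell$ lies in $\ell+\mathfrak m^\perp$. It is open there by dimension, and closed because the group is unipotent. So it is all of $\ell+\mathfrak m^\perp$. The stabilizer of $\ell$ lies in $\exp\mathfrak m$, and the vectors $s^{-1}\pa s/\pa q_i$ form a basis modulo $\mathfrak m$. Therefore
$$
q_i\qquad\text{and}\qquad p_i=\ell\Big(e^{-y}s^{-1}\frac{\pa s}{\pa q_i}\,e^y\Big)
$$
are birational coordinates on $O$. Since $\ell([\mathfrak m,\mathfrak m])=0$, for fixed $t$ we have
$$
\ell(\phi^{-1}d\phi)=\sum p_i\,dq_i+d\big(\ell(y)\big).
$$

Collect the coordinates of all factors in \eqref{product}, and put $\mathcal G=\sum_j\ell_j(y_j)$. By Lemma~\ref{reduction}, both $\mathcal G$ and $\Theta$ are rational in $(p,q,t)$. The form $\Theta-\sum p\,dq-d\mathcal G$ vanishes on the fibres $t={\rm const}$. It therefore equals $-\sum\mathsf H_k\,dt_k$ with rational $\mathsf H_k$. This proves \eqref{act}.

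By Proposition~\ref{exist}, each point of $\At$ lies on an isomonodromic family parametrized by the times. Let $\delta_1$ be its tangent vector over $\pa/\pa t_k$, with a lift satisfying \eqref{iso}. Then $\nabla_0\xi_1=-\delta_1Q'=-\delta_1A_0$. For any $\delta_2$, Theorem~\ref{thmdet} gives
$$
d\Theta(\delta_1,\delta_2)=\sum\res\tr\big(\xi_2(\nabla_0\xi_1+\delta_1A_0)-\xi_1\,\delta_2A_0\big)=\sum\res\tr(\delta_1Q\,\delta_2A_0)=0 .
$$
So $\delta_1$ lies in the kernel of $\sum dp_i\wedge dq_i-\sum d\mathsf H_l\wedge dt_l$. The coefficients of $dp_i$ and $dq_i$ in this condition are Hamilton's equations.
\end{proof}

\begin{remark}
The same proof applies to traceless systems, with $SL_n$ in place of $GL_n$. For the systems of \cite{JMU,IP}, one can take $\mathfrak m$ to be the upper triangular series together with all terms of degree at least the Poincar\'e rank. Then
$$
\mathcal G=\sum_j\res\tr\big(Q_j'\,\log\mathsf d_j\big),
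$$
where $\mathsf d_j(z)$ is the diagonal factor in the lower--diagonal--upper decomposition of $F_j(0)^{-1}F_j(z)$.
\end{remark}

\begin{thebibliography}{99}\small
\bibitem{AMM} A. Alekseev, A. Malkin, E. Meinrenken, Lie group valued moment maps, J. Differential Geom. 48 (1998).
\bibitem{BD} M. Babich, S. Derkachov, On rational symplectic parametrization of the coadjoint orbit of $GL(N)$. Diagonalizable case, St. Petersburg Math. J. 22 (2011).
\bibitem{BJL} W. Balser, W. Jurkat, D. Lutz, A general theory of invariants for meromorphic differential equations I, II, Funkcial. Ekvac. 22 (1979).
\bibitem{BS} A. Beilinson, V. Schechtman, Determinant bundles and Virasoro algebras, Comm. Math. Phys. 118 (1988).
\bibitem{BZB} D. Ben-Zvi, I. Biswas, Theta functions and Szeg\H o kernels, Int. Math. Res. Not. (2003).
\bibitem{Ber} M. Bertola, The dependence on the monodromy data of the isomonodromic tau function, Comm. Math. Phys. 294 (2010); correction, ibid. (2021).
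\bibitem{BK} M. Bertola, D. Korotkin, Tau-functions and monodromy symplectomorphisms, arXiv:1910.03370.
\bibitem{BM} M. Bertola, M. Y. Mo, Isomonodromic deformation of resonant rational connections, arXiv:nlin/0510011.
\bibitem{BNR} M. Bertola, C. Norton, G. Ruzza, Higgs fields, non-abelian Cauchy kernels and the Goldman symplectic structure, arXiv:2102.09520.
\bibitem{BH} I. Biswas, J. Hurtubise, Meromorphic connections, determinant line bundles and the Tyurin parametrization, arXiv:1907.00133.
\bibitem{Bo1} P. Boalch, Symplectic manifolds and isomonodromic deformations, Adv. Math. 163 (2001).
\bibitem{Bo2} P. Boalch, Quasi-Hamiltonian geometry of meromorphic connections, Duke Math. J. 139 (2007).
\bibitem{Bo3} P. Boalch, Geometry and braiding of Stokes data; fission and wild character varieties, Ann. of Math. 179 (2014).
\bibitem{BY} P. Boalch, D. Yamakawa, Twisted wild character varieties, arXiv:1512.08091.
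\bibitem{CG} L. Corwin, F. Greenleaf, Representations of nilpotent Lie groups and their applications, Part I, Cambridge University Press, 1990.
\bibitem{DDG} F. Del Monte, H. Desiraju, P. Gavrylenko, Monodromy dependence and symplectic geometry of isomonodromic tau functions on the torus, arXiv:2211.01139.
\bibitem{EFW} D. Eriksson, G. Freixas i Montplet, R. Wentworth, Complex Chern--Simons bundles in the relative setting, arXiv:2109.02033.
\bibitem{Fay} J. Fay, Theta functions on Riemann surfaces, Lecture Notes in Math. 352, Springer, 1973.
\bibitem{GMR} I. Gaiur, M. Mazzocco, V. Rubtsov, Isomonodromic deformations: confluence, reduction and quantisation, arXiv:2106.13760.
\bibitem{In} M. Inaba, Moduli space of factorized ramified connections and generalized isomonodromic deformation, SIGMA 19 (2023), 013.
\bibitem{ILP} A. Its, O. Lisovyy, A. Prokhorov, Monodromy dependence and connection formulae for isomonodromic tau functions, Duke Math. J. 167 (2018).
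\bibitem{IP} A. Its, A. Prokhorov, On some Hamiltonian properties of the isomonodromic tau functions, arXiv:1803.04212.
\bibitem{Jef} L. Jeffrey, Extended moduli spaces of flat connections on Riemann surfaces, Math. Ann. 298 (1994).
\bibitem{JMU} M. Jimbo, T. Miwa, K. Ueno, Monodromy preserving deformation of linear ordinary differential equations with rational coefficients I, Physica D 2 (1981).
\bibitem{KM} J.-L. Koszul, B. Malgrange, Sur certaines structures fibr\'ees complexes, Arch. Math. 9 (1958).
\bibitem{Kri} I. Krichever, Isomonodromy equations on algebraic curves, canonical transformations and Whitham equations, Moscow Math. J. 2 (2002).
\bibitem{LR} M. Loday-Richaud, Stokes phenomenon, multisummability and differential Galois groups, Ann. Inst. Fourier 44 (1994).
\bibitem{Mal} B. Malgrange, Sur les d\'eformations isomonodromiques I, II, Progr. Math. 37, Birkh\"auser, 1983.
\bibitem{Pal} J. Palmer, Zeros of the Jimbo, Miwa, Ueno tau function, J. Math. Phys. 40 (1999).
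\bibitem{Sev} P. \v Severa, Moduli spaces of flat connections and Morita equivalence of quantum tori, Doc. Math. 17 (2012).
\bibitem{St} R. Steinberg, Lectures on Chevalley groups, Yale University, 1968.
\bibitem{Tate} J. Tate, Residues of differentials on curves, Ann. Sci. \'Ecole Norm. Sup. 1 (1968).
\bibitem{Wo} N. Woodhouse, The symplectic and twistor geometry of the general isomonodromic deformation problem, J. Geom. Phys. 39 (2001).
\bibitem{Ya} D. Yamakawa, Fundamental two-forms for isomonodromic deformations, J. Integrable Syst. 4 (2019).
\end{thebibliography}

\end{document}
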